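\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,bm,cite}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\1}{\bm{1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Localization on a single island and replica symmetry for parabolic Anderson model with delta initial condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

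\begin{document}
\maketitle

\begin{abstract}
Let $u$ solve the parabolic Anderson model on $\R^d$, $d\ge1$, with initial condition $\delta_0$ and a Gaussian noise that is white in time and has a smooth, compactly supported spatial covariance. Suppose that the total mass of $u$ decays exponentially; this is so at every noise strength when $d\le2$. We prove that the mass of $u(t)$ then lies within a tight distance of its highest peak, uniformly in $t$. We also prove that the associated directed polymer follows a single favorite path, and that the overlap of two replicas converges to a constant wherever the free energy is differentiable. This establishes the favorite region conjecture for the model in every dimension. The proofs use no exact solvability.
\end{abstract}

\noindent{\it Running head:} One island for PAM.

\section{Introduction}

Consider the {\em parabolic Anderson model} in dimension $d\ge1$,
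\begin{equation}\label{PAM}
	\partial_t u(t\,,x)=\tfrac12\Delta u(t\,,x)+\beta\, u(t\,,x)\eta(t\,,x),\qquad u(0)=\delta_0,
\end{equation}
understood in the It\^o--Walsh sense. Here $\beta>0$ and $\eta(t)=\phi*\xi(t)$, where $\xi$ is space-time white noise and $\phi\in C_c^\infty(\R^d)$ is nonnegative with $\|\phi\|_{L^2}=1$. Thus $\eta$ is white in time and has spatial covariance
\[
	f(x):=\int_{\R^d}\phi(x+y)\phi(y)\,\d y,\qquad 0\le f\le f(0)=1.
\]

Let $\bm p_t$ be the standard heat kernel. The ratio $u(t\,,x)/\bm p_t(x)$ is stationary in $x$. Chen, Khoshnevisan, Nualart, and Pu \cite{CKNP} proved, for space-time white noise on the line, that this ratio is ergodic and that its spatial averages obey a central limit theorem. Khoshnevisan, Nualart, and Pu \cite{KNP} treated colored noise on $\R^d$. In those results $t$ is fixed, and no single location has a visible effect on a large average. For large $t$ one expects the opposite: intermittency should place the mass of $u(t)$ on a few small islands \cite{CM}. The aim of this paper is to show that there is exactly one such island.

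Define the total mass and its exponential rate by
\[
	Z_t:=\int_{\R^d}u(t\,,x)\,\d x,\qquad F(t):=\E\log Z_t,\qquad
	\lambda=\lambda(\beta):=\lim_{t\to\infty}\frac{F(t)}{t}\in[-\beta^2/2\,,0].
\]
The limit exists by superadditivity. Let $x_t$ be any measurable choice of a point at which $u(t)$ attains its maximum. We have three main results.

\begin{theorem}\label{th:island}
	If $\lambda<0$, then
	\begin{equation}\label{island}
		\lim_{K\to\infty}\,\sup_{t\ge1}\,
		\E\left[\frac1{Z_t}\int_{|x-x_t|>K}u(t\,,x)\,\d x\right]=0.
	\end{equation}
	If $\lambda=0$, then $\sup_{y}Z_t^{-1}\int_{|x-y|\le K}u(t\,,x)\,\d x\to0$ in $L^1(\Omega)$ as $t\to\infty$, for every $K>0$. The first case occurs for every $\beta>0$ when $d\le2$, and for all large $\beta$ when $d\ge3$.
\end{theorem}

The second theorem follows the mass back in time. For a continuous path $X$ put
\[
	H_{s,t}(X):=\int_{(s,t)\times\R^d}\phi(X_r-y)\,\xi(\d r\,\d y),\qquad
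	\cE_{s,t}(X):=\exp\left(\beta H_{s,t}(X)-\tfrac12\beta^2(t-s)\right).
\]
Let $\mathbf P$ be Wiener measure, with expectation $\mathbf E$. Then $Z_t=\mathbf E[\cE_{0,t}]$, and the {\em polymer measure} is $Z_t^{-1}\cE_{0,t}(X)\,\mathbf P(\d X)$. Its endpoint has density $u(t)/Z_t$. We write $\<\,\cdot\,\>_t$ for the average over independent samples $X^1,X^2,\ldots$ from this measure, called {\em replicas}. Let $\gamma_t(r)$ be the coordinatewise (lower) median of $X_r$ under the polymer measure. The path $\gamma_t$ depends only on the noise.

\begin{theorem}\label{th:path}
	If $\lambda<0$, then
	\begin{equation}\label{path}
		\lim_{K\to\infty}\,\sup_{0\le r\le t<\infty}\E\left\<\1_{\{|X^1_r-X^2_r|>K\}}\right\>_t=0.
	\end{equation}
	The same is true with $\gamma_t(r)$ in place of $X^2_r$.
\end{theorem}

In particular, the polymer spends all but an arbitrarily small fraction of its time in a corridor of bounded width around $\gamma_t$. The function $\lambda(\beta)+\beta^2/2$ is convex, so the differentiability assumption of the next theorem excludes at most countably many $\beta$.

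\begin{theorem}\label{th:RS}
	If $\lambda(\beta)<0$ and $\lambda$ is differentiable at $\beta$, then
	\[
		\lim_{t\to\infty}\E\left\<\left|\frac1t\int_0^tf(X^1_r-X^2_r)\,\d r+\frac{\lambda'(\beta)}{\beta}\right|\right\>_t=0.
	\]
\end{theorem}

Thus replica symmetry is not broken in any finite dimension. On a tree it is broken throughout the low-temperature phase; see Derrida and Spohn \cite{DS}.

\bigskip
\noindent{\bf Open problem:} When $\lambda<0$, does the shape $u(t\,,x_t+\cdot)/Z_t$ of the island converge in law as $t\to\infty$?
\bigskip

We next place these theorems among earlier results. First, Theorem \ref{th:island} is the statement known for directed polymers as the {\em favorite region conjecture}; see Comets \cite{Comets} for background. For lattice polymers, Carmona and Hu \cite{CH} and Comets, Shiga, and Yoshida \cite{CSY} showed that the most likely endpoint carries positive mass, on average over time. Bates and Chatterjee \cite{BC} proved that the endpoint law is asymptotically atomic, and that it is concentrated in one bounded region along a set of times of positive density. Their limit objects may consist of several infinitely distant pieces, and they left open whether there is only one. Br\"oker and Mukherjee \cite{BM} and Bakhtin and Seo \cite{BS} extended this theory to continuous space. The one-island statement has been proved for two exactly solvable models with $d=1$: the stationary log-gamma polymer, by Comets and Nguyen \cite{CN}, and \eqref{PAM} with space-time white noise, by Das and Zhu \cite{DZ}. We know of no earlier proof for a non-integrable model, or for $d\ge2$. The last assertion of Theorem \ref{th:island} has well-known lattice counterparts \cite{CV,Lacoin}, and we include a proof for completeness.

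Secondly, regarding Theorems \ref{th:path} and \ref{th:RS}, path localization was studied by Comets and Cranston \cite{CC}, Chatterjee \cite{Chatterjee}, and Bates \cite{Bates}. At a fixed temperature, those works give a positive overlap with one path or with finitely many paths. They do not exclude several competing corridors.

Lastly, we describe the method, which has three steps.
\begin{enumerate}
\item The local mass can exceed its typical growth by a factor $A$, within time $O(\log A)$, with probability $A^{-o(1)}$. This step uses the polynomial volume growth of $\R^d$. It combines fractional moments, as in Comets and Vargas \cite{CV}, with supermultiplicativity and the counting of exceptional sites, as used in weak disorder by Junk \cite{Junk} and Junk and Lacoin \cite{JL}.
\item If polynomially many locations competed for the polymer, then one of them would profit from such a burst in an inserted slab of fresh noise. The free energy would then grow faster than it does. This cavity argument rests on the shear invariance behind the stationarity of $u(t)/\bm p_t$.
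\item Gaussian integration by parts yields local identities of Ghirlanda--Guerra type \cite{GG}. As in the theory of spin glasses \cite{Panchenko}, these allow either one state or polynomially many. The second step leaves only the first option.
\end{enumerate}
We do not treat lattice models or non-Gaussian noise.

After some preliminaries in \S\ref{sec:pre}, the first two steps are carried out in \S\ref{sec:tail} and \S\ref{sec:sparse}. Theorem \ref{th:path} is proved in \S\ref{sec:path}, and the other two theorems in \S\ref{sec:rest}. The Appendix contains two technical lemmas.

We end with some notation. We write $\|\cdot\|_k$ for the $L^k(\Omega)$ norm, $\{\cF_t\}$ for the filtration of $\xi$, and $a_-:=\max(-a\,,0)$. The unit cubes are $Q_z:=z+[0\,,1)^d$, $z\in\Z^d$. The law of $X_r$ under the polymer measure of length $t$ is $\rho_{t,r}$. Positive constants $c,C$ may depend on $d,\phi,\beta$ and on parameters that have been fixed, and may change from line to line. Brownian scaling replaces $(\phi\,,\beta)$ by $(\varepsilon^{d/2}\phi(\varepsilon\,\cdot)\,,\varepsilon\beta)$, and the theorems for the rescaled model imply those for the original one when $\varepsilon\le1$. We may and do assume, therefore, that
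\begin{equation}\label{flat}
	f(x)\ge\theta:=\frac{2d+1}{2d+2}\qquad\text{whenever }|x|\le4\sqrt d.
\end{equation}

\section{Preliminaries}\label{sec:pre}

\subsection{Feynman--Kac formula and shear invariance}

The fundamental solution of \eqref{PAM} is
\[
	G(s\,,x\,;t\,,y)=\bm p_{t-s}(y-x)\,U(s\,,x\,;t\,,y),
\]
where $U(s\,,x\,;t\,,y)$ is the average of $\cE_{s,t}$ over the Brownian bridge from $(s\,,x)$ to $(t\,,y)$; see \cite{MSZ} for this construction. It satisfies the Chapman--Kolmogorov equations, and $u(t\,,x)=G(0\,,0\,;t\,,x)$. Set $U_s:=U(0\,,0\,;s\,,0)$. We have
\begin{equation}\label{cov}
	\Cov\left(H_{s,t}(X)\,,H_{s,t}(X')\right)=\int_s^tf(X_r-X'_r)\,\d r.
\end{equation}
Consequently, for every nonrandom continuous path $\psi$, the field $(s\,,t\,,X)\mapsto H_{s,t}(X+\psi)$ has the same law as $H$. We call this {\em shear invariance}. For example, $U(s\,,x\,;t\,,y)$ has the law of $U_{t-s}$.

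\begin{lemma}\label{lem:incr}
	Let $Y:=X^1-X^2$. Then $\E\<|Y_s-Y_r|^2\>_t\le2d(s-r)$ for all $0\le r\le s\le t$.
\end{lemma}

\begin{proof}
	Let $V$ be one coordinate of $X_s-X_r$. By the Cameron--Martin formula,
	$Z_t\<\e^{aV}\>_t=\e^{a^2(s-r)/2}\,\mathbf E[\cE_{0,t}(X+\psi)]$ for a nonrandom path $\psi$. Shear invariance gives $\E\log\<\e^{aV}\>_t=a^2(s-r)/2$. Adding the identities for $a$ and $-a$, we get
	\[
		a^2(s-r)=\E\log\left\<\cosh(a(V^1-V^2))\right\>_t\ge\E\log\left(1+\tfrac12a^2\<(V^1-V^2)^2\>_t\right).
	\]
	Divide by $a^2$, let $a\to0$, and apply Fatou's lemma.
\end{proof}

\subsection{Gaussian integration by parts and concentration}

Let $L(X)$ be a family of Wiener integrals with respect to $\xi$, indexed by paths and with bounded variance. Put $c^{l}:=\Cov(L(X^1)\,,H_{0,t}(X^l))$, computed with the paths held fixed. Let $\Psi=\Psi(h\,;X^1,\ldots,X^n)$ be $C^1$ in $h$, with $\Psi(0\,;\cdot)$ and $\partial_h\Psi$ bounded. The duality formula of Malliavin calculus \cite[\S1.2]{Nualart}, applied for fixed paths, gives
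\begin{equation}\label{IBP}
	\E\<L(X^1)\Psi\>_t=\E\left\<\Var[L(X^1)]\,\partial_h\Psi\right\>_t
	+\beta\,\E\Big\<\Psi\cdot\Big(\sum_{l=1}^nc^{l}-nc^{n+1}\Big)\Big\>_t,
\end{equation}
where $\Psi$ and $\partial_h\Psi$ are evaluated at $h=L(X^1)$. There is no problem of integrability, since $\cE_{0,t}(X)$ and $Z_t$ have positive and negative moments of all orders. The choice $L=H_{r,s}$, $n=1$, $\Psi=h$ and the Cauchy--Schwarz inequality show that
\begin{equation}\label{energy}
	\E\<H_{r,s}(X)^2\>_t\le C\qquad\text{for }0\le r\le s\le t\text{ with }s-r\le1.
\end{equation}

If $\nu$ is a nonzero finite measure on paths, then $V:=\log\int\cE_{0,t}\,\d\nu$ is a $\beta\sqrt t$-Lipschitz function of the white noise. Gaussian concentration yields
\begin{equation}\label{conc}
	\Var(V)\le\beta^2t,\qquad\P\{|V-\E V|>a\}\le2\e^{-a^2/(2\beta^2t)}.
\end{equation}

\subsection{On the increments of the free energy}

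By It\^o's formula, $F$ is continuously differentiable and
\begin{equation}\label{Ito}
	F'(t)=-\tfrac12\beta^2\,\E\<f(X^1_t-X^2_t)\>_t.
\end{equation}
The next lemma allows us to work at every time, rather than on average over time.

\begin{lemma}\label{lem:F'}
	$\lim_{t\to\infty}F'(t)=\lambda$.
\end{lemma}

\begin{proof}
	Put $\phi_t(x):=t^{1/2+d/4}\phi(\sqrt t\,x)$ and $K_t(X):=\int_{(0,1)\times\R^d}\phi_t(X_r-y)\,\xi(\d r\,\d y)$. Brownian scaling and a comparison of covariances give
	\[
		F(t)+\tfrac12\beta^2t=\E\log\mathbf E\,\e^{\beta K_t(X)}.
	\]
	We have $\|\phi_t\|_{L^2}=t^{1/2}$ and $\|\partial_t^2\phi_t\|_{L^2}=Ct^{-3/2}$. For $0<h\le t/2$, let $L:=K_{t+h}+K_{t-h}-2K_t$. Then $|\Cov(L(X)\,,K_t(X'))|\le Ch^2/t$ for all paths $X,X'$. Let $\<\,\cdot\,\>$ be the Gibbs average with Hamiltonian $\beta K_t$. Jensen's inequality, followed by the analogue of \eqref{IBP} with $\Psi=1$, gives
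	\[
		F(t+h)+F(t-h)-2F(t)\ge\beta\,\E\<L\>\ge-Ch^2/t.
	\]
	Hence $F(t)+Ct\log t$ is convex. Comparing its derivative at $t$ with its chords on $[t\,,(1+\varepsilon)t]$ and $[(1-\varepsilon)t\,,t]$, we obtain
	\[
		\frac{F(t)-F((1-\varepsilon)t)}{\varepsilon t}-C\varepsilon\le F'(t)\le\frac{F((1+\varepsilon)t)-F(t)}{\varepsilon t}+C\varepsilon.
	\]
	Let $t\to\infty$ and then $\varepsilon\downarrow0$.
\end{proof}

\section{Asymptotic behavior of the upper tail}\label{sec:tail}

Lemma \ref{lem:one-step} of the Appendix provides random variables $\Xi_s(z\,,z')$ and $\Theta_s(z)$, determined by the noise in the time interval $(s\,,s+1)$, such that
\begin{equation}\label{one-step}
	G(s\,,\cdot\,;s+1\,,\cdot)\le\Xi_s(z\,,z')\ \text{ on }Q_z\times Q_{z'},\qquad
	G(s\,,\cdot\,;s+1\,,\cdot)\ge\Theta_s(z)\ \text{ on }Q_z\times Q_z.
\end{equation}
Moreover, $\E\,\Xi_s(z\,,z')\le C\e^{-c|z-z'|^2}$ and $\P\{\Theta_s(z)\ge c_0\}\ge\frac12$ for a constant $c_0\in(0\,,1)$, and $\Theta_s(z)$ involves only the noise within a bounded distance of $z$.

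We measure local mass against the typical growth. For integers $n\ge0$, let
\[
	v_n(y):=\e^{-\lambda n}\int_{Q_0}G(0\,,x\,;n\,,y)\,\d x,\qquad
	M_n(z):=\int_{Q_z}v_n,\qquad W_n:=\sum_{z}M_n(z),
\]
with $v_0=\1_{Q_0}$. Define $M^*:=\sup_{n,z}M_n(z)$ and its tail exponent
\[
	m_*:=\sup\Big\{m\ge0:\ \sup_{a\ge1}a^m\,\P\{M^*>a\}<\infty\Big\}.
\]
Since $\|U_n\|_3\le\e^{\beta^2n}$ and $-\lambda\le\beta^2/2$, the Gaussian decay of $\bm p_n$ shows that, for each $m>0$ and all large $L$,
\begin{equation}\label{far}
	\sum_{|z|>L^2}\|M_n(z)\|_3^m\le\e^{-L^2}\qquad\text{for all }n\le L.
\end{equation}
Jensen's inequality also gives
\begin{equation}\label{Wn}
	\E\log W_n\ge F(n)-\lambda n=o(n).
\end{equation}

\begin{lemma}\label{lem:boost}
	For every $m>m_*$ there are $c,C>0$ such that, for all $A\ge2$,
	\[
		\P\{M_n(z)>A\text{ for some }n\le C\log A\text{ and some }z\}\ge cA^{-m}.
	\]
\end{lemma}

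\begin{proof}
	Because $m>m_*$, we can find $b\ge2$ and an integer $N$ such that, with probability at least $2b^{-m}$, some $M_n(z)$ with $n\le N$ exceeds $b/c_0$. Stop at the first such $n$ and select such a $z$. If in addition $\Theta_n(z)\ge c_0$, then $v_{n+1}\ge b\1_{Q_z}$. Thus, with probability at least $b^{-m}$, the solution dominates $b$ times a translate of its initial condition at some time $\le N+1$. By linearity and the strong Markov property, this happens $j$ times in succession with probability at least $b^{-mj}$. Take the least $j$ with $b^j>A$.
\end{proof}

\begin{lemma}\label{lem:bm}
	Let $b_m(n):=\E\sum_zM_n(z)^m$. For $0<m\le3$ and all $n\ge1$,
	\[
		b_m(n)\ge c\,n^{-d\max(m-1,0)/2}.
	\]
\end{lemma}

\begin{proof}
	If $m>1$, use Jensen's inequality and the bound $\E M_n(z)\ge cn^{-d/2}$, valid for $|z|\le\sqrt n$.

	Let $m\le1$. By \eqref{one-step}, $v_{n+1}\le\e^{-\lambda}\sum_{z,z'}M_n(z)\Xi_n(z\,,z')\1_{Q_{z'}}$. Evolve this bound for $k$ further units of time. Subadditivity of $x\mapsto x^m$ and independence give
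	\[
		b_m(n+k+1)\le C\,b_m(n)\,b_m(k).
	\]
	Hence $a_n:=Cb_m(n-1)$ is submultiplicative. By \eqref{Wn}, $b_m(n)\ge\E W_n^m\ge\e^{-o(n)}$. It follows that $a_n\ge\liminf_{j}a_{jn}^{1/j}\ge1$.
\end{proof}

The following dichotomy is the heart of this section. A positive but small value of $m_*$ would offer more opportunities for a large burst than the definition of $m_*$ permits.

\begin{proposition}\label{pr:dichotomy}
	Either $m_*=0$ or $m_*\ge1+2/d$.
\end{proposition}

\begin{proof}
	Suppose that $0<m_*<1+2/d$. Fix $\kappa\in(0\,,1)$ with $\kappa\ge d(m_*-1)/2$, and set
	\[
		\varepsilon:=(1-\kappa)/4,\qquad J:=2(2d+1)/m_*.
	\]
	Fix $\nu\in(0\,,m_*/2]$ with $2J\nu\le\varepsilon$. For a large integer $L$, let
	\[
		\delta:=L^{-J},\qquad A:=L^{2(2d+1)/\nu},\qquad B:=A/\delta.
	\]
	Since $B$ is a fixed power of $L$, we can fix $\nu'\in(0\,,\nu]$ with $B^{2\nu'}\le L^\varepsilon$. Put $m:=m_*-\nu$ and $m':=m_*+\nu'$. Finally, define
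	\[
		\sigma_a:=\inf\{n:M_n(z)>a\text{ for some }z\},\qquad
		\Lambda_n:=\{z:|z|\le L^2,\ M_n(z)\ge\delta\}.
	\]

	{\em Step 1.} Let $1\le n\le L$. We discard three contributions to $b_m(n)$.
	The sites with $|z|>L^2$ contribute at most $\e^{-L^2}$, by \eqref{far}. The other sites outside $\Lambda_n$ contribute at most $CL^{2d}\delta^m$. On the event $\{M^*>A\}$, the sites in $\Lambda_n$ contribute at most $CL^{2d}A^{-\nu/2}\,\E[(M^*)^{m_*-\nu/2}]$. All three quantities are $O(1/L)$, whereas $b_m(n)\ge cL^{-\kappa}$ by Lemma \ref{lem:bm}. On $\Lambda_n$ we have $M_n(z)^{m'-m}\ge\delta^{2\nu}\ge L^{-\varepsilon}$. Therefore
	\begin{equation}\label{many}
		\E\Big[\1_{\{\sigma_A>n\}}\sum_{z\in\Lambda_n}M_n(z)^{m'}\Big]\ge cL^{-\kappa-\varepsilon}.
	\end{equation}

	{\em Step 2.} Condition on $\cF_n$ and suppose that $\sigma_A>n$. For $z\in\Lambda_n$ put $A_z:=2B/(c_0M_n(z))$, which lies in $[2\,,L^C]$. Let $\tau:=\lceil C'\log L\rceil$, where $C'$ is a large constant. Consider the copy of $v$ started from $\1_{Q_z}$ at time $n+1$. By Lemma \ref{lem:boost}, with probability at least $cA_z^{-m'}$ it gives mass more than $A_z$ to some cube at an integer time $\le n+\tau$.

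	Remove from this copy the paths that travel farther than $\tau^2$ from their starting point. The expected removed mass, summed over these times, is at most $C\e^{-c\tau^3}$. This is smaller than every power of $1/L$. Let $\mathcal B_z$ be the event that $\Theta_n(z)\ge c_0$ and that the remaining paths give mass more than $A_z/2$ to some cube at one of these times. By Markov's inequality,
	\[
		\P(\mathcal B_z\mid\cF_n)\ge\pi_z:=c\,(M_n(z)/B)^{m'}.
	\]
	On $\mathcal B_z$ we have $\sigma_B\le n+\tau$. Also $\sum_{z\in\Lambda_n}\pi_z\le CL^{2d}\delta^{m'}\le1$.

	The events $\mathcal B_z$ attached to sites at mutual distance more than $C\tau^2$ are conditionally independent. Split $\Z^d$ into $O(\tau^{2d})$ sublattices with this spacing, and keep the one on which the sum of the $\pi_z$ is largest. Since $1-\e^{-x}\ge x/2$ on $[0\,,1]$, we find that
	\begin{equation}\label{hit}
		\P(\sigma_B\le n+\tau\mid\cF_n)\ge c\,\tau^{-2d}B^{-m'}\sum_{z\in\Lambda_n}M_n(z)^{m'}\qquad\text{on }\{\sigma_A>n\}.
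	\end{equation}

	{\em Step 3.} Note that $\sigma_B\ge\sigma_A$. Sum over $n\le L$ and use \eqref{many} and \eqref{hit}:
	\[
		c\,\tau^{-2d}B^{-m'}L^{1-\kappa-\varepsilon}\le\sum_{n=1}^L\P\{n<\sigma_B\le n+\tau\}\le\tau\,\P\{M^*>B\}\le C\tau B^{-m_*+\nu'}.
	\]
	This says that $L^{3\varepsilon}\le C\tau^{2d+1}B^{2\nu'}\le C(\log L)^{2d+1}L^\varepsilon$, which is false for large $L$.
\end{proof}

We record one more consequence of \eqref{far}. If $1\le q<\min(m_*\,,3)$, then
\begin{equation}\label{poly}
	\|W_n\|_q\le Cn^{2d}\|M^*\|_q+C\le Cn^{2d}\qquad\text{for all }n\ge1.
\end{equation}

\begin{proposition}\label{pr:burst}
	Suppose that $\lambda<0$.
	\begin{enumerate}
	\item[{\rm(a)}] $\E(\log U_s-\lambda s)_-=o(s)$ as $s\to\infty$ through the integers.
	\item[{\rm(b)}] For every $\varepsilon>0$ there is a $C$ with the following property. For every large $n$ there is an integer $s\in[2\,,C\log n]$ such that
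	$\P\{U_s\ge2n^2\e^{\lambda s}\}\ge n^{-\varepsilon}$.
	\end{enumerate}
\end{proposition}

\begin{proof}
	Let $M'$ be the copy of $M$ started at time $1$. By \eqref{one-step} and the bound $\bm p_{j+2}\le1$,
	\[
		U(0\,,0\,;j+2\,,z)\ge G(0\,,0\,;j+2\,,z)\ge\Theta_0(0)\,\e^{\lambda j}M'_j(z)\,\Theta_{j+1}(z).
	\]
	The three random factors are independent. By shear invariance, for all $j$, $z$, and $a>0$,
	\begin{equation}\label{transfer}
		\P\left\{U_{j+2}\ge c_0^2\,a\,\e^{\lambda(j+2)}\right\}\ge\tfrac14\P\{M_j(z)\ge a\}.
	\end{equation}

	(a) Fix $\varepsilon>0$. By \eqref{Wn} and \eqref{conc}, $\P\{W_j\ge\e^{-\varepsilon j}\}\to1$. In view of \eqref{far}, for large $j$ there is a $z$ with $\P\{M_j(z)\ge\e^{-2\varepsilon j}\}\ge cj^{-2d}$. Then \eqref{transfer} gives $\P\{\log U_s\ge(\lambda-3\varepsilon)s\}\ge cs^{-2d}$ for large $s$. By \eqref{conc}, this forces $\E\log U_s\ge(\lambda-4\varepsilon)s$. Hence $\E(\log U_s-\lambda s)_-\le4\varepsilon s+\beta\sqrt s$.

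	(b) Since $\E W_n=\e^{-\lambda n}$ grows exponentially, \eqref{poly} rules out $m_*>1$. So $m_*=0$ by Proposition \ref{pr:dichotomy}. Apply Lemma \ref{lem:boost} with $m=\varepsilon/4$ and $A=2n^2/c_0^2$, and put $L:=\lceil C\log A\rceil$. By \eqref{far}, the sites with $|z|>L^2$ contribute at most $L\e^{-L^2}$ to the probability in that lemma. There are $O(L^{2d+1})$ remaining pairs $(j\,,z)$ with $j\le L$. One of them satisfies $\P\{M_j(z)>A\}\ge cn^{-\varepsilon/2}L^{-2d-1}$, and \eqref{transfer} finishes the proof.
\end{proof}

\section{Sparsity of the polymer marginals}\label{sec:sparse}

We first compute the effect of inserting a slab of fresh noise at time $r$.

\begin{lemma}\label{lem:insert}
	Let $U'$ be a copy of $U$, built from an independent noise. For all $0\le r\le t$ and $s>0$,
	\[
		F(t+s)-F(t)\ge\E\log\int U'(0\,,x\,;s\,,x)\,\rho_{t,r}(\d x).
	\]
\end{lemma}

\begin{proof}
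	Let $\mu(\d x):=u(r\,,x)\,\d x$ (or $\delta_0$ if $r=0$). Let $V(y)$ be the total mass at time $t+s$ of the solution started from $\delta_y$ at time $r+s$. Then
	\[
		Z_{t+s}=\int\d z\,\bm p_s(z)\int\mu(\d x)\,U(r\,,x\,;r+s\,,x+z)\,V(x+z).
	\]
	Apply Jensen's inequality to the $\d z$-integral. For fixed $z$, shear by the path that vanishes up to time $r$, is linear on $[r\,,r+s]$, and equals $z$ afterwards. This shows that the law of the inner integral does not depend on $z$. Therefore
	\[
		F(t+s)\ge\E\log\int\mu(\d x)\,U(r\,,x\,;r+s\,,x)\,V(x).
	\]
	The measure $V(x)\mu(\d x)$ has the law of $Z_t\rho_{t,r}$, and it is independent of the noise in $(r\,,r+s)$.
\end{proof}

For a probability measure $\rho$ on $\R^d$, define
\[
	\mathcal N_n(\rho):=\sum_{z\in\Z^d}\min\{1\,,n\rho(Q_z)\}.
\]
This bounds the expected number of cubes that are visited by $n$ independent samples from $\rho$.

\begin{proposition}\label{pr:sparse}
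	If $\lambda<0$, then for every $m>0$,
	\[
		\lim_{n\to\infty}\,\limsup_{t\to\infty}\,\sup_{0\le r\le t}\P\{\mathcal N_n(\rho_{t,r})\ge n^m\}=0.
	\]
\end{proposition}

\begin{proof}
	Let $n$ be large, and take $s\le C\log n$ from Proposition \ref{pr:burst}(b) with $\varepsilon=m/3$. Let $\widetilde U(x)$ be the contribution to $U'(0\,,x\,;s\,,x)$ of the bridges that stay within distance $(\log n)^2$ of $x$. The omitted contribution has mean at most $C\e^{-c(\log n)^3}$, while $\e^{\lambda s}\ge n^{-C}$. Hence the events $\mathcal B_x:=\{\widetilde U(x)\ge n^2\e^{\lambda s}\}$ have a common probability $\pi\ge n^{-m/2}$. Moreover, $\mathcal B_x$ and $\mathcal B_y$ are independent when $|x-y|>3(\log n)^2$.

	Write $\rho:=\rho_{t,r}$ and $\mathcal N:=\mathcal N_n(\rho)$, and define
	\[
		\tilde\rho:=\sum_{z:\rho(Q_z)>0}\min\{1\,,n\rho(Q_z)\}\,\rho(\,\cdot\mid Q_z),\qquad
		S:=\int\1_{\mathcal B_x}\,\tilde\rho(\d x).
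	\]
	The measure $\tilde\rho$ has total mass $\mathcal N$, gives mass at most one to each cube, and satisfies $\tilde\rho\le n\rho$. Given $\rho$, the variable $S$ thus has mean $\pi\mathcal N$ and variance at most $C(\log n)^{2d}\pi\mathcal N$. By Chebyshev's inequality, $\P(S\ge1\mid\rho)\ge\frac12$ on $\{\mathcal N\ge n^m\}$.

	Now consider
	\[
		V:=\log\int U'(0\,,x\,;s\,,x)\,\rho(\d x)-\lambda s.
	\]
	If $S\ge1$, then $V\ge\log n$. Jensen's inequality and Proposition \ref{pr:burst}(a) give $\E V_-\le\E(\log U_s-\lambda s)_-=o(\log n)$, uniformly in $(t\,,r)$. By Lemma \ref{lem:insert},
	\[
		\tfrac12\P\{\mathcal N\ge n^m\}\log n-o(\log n)\le\E V\le F(t+s)-F(t)-\lambda s.
	\]
	For fixed $n$, the right side tends to zero as $t\to\infty$, by Lemma \ref{lem:F'}.
\end{proof}

\section{Proof of Theorem \ref{th:path}}\label{Sec5}\label{sec:path}

Throughout this section $\lambda<0$. Take any sequences with $L_k\le r_k\le t_k$, where the $L_k$ are integers that tend to infinity. Let $\PP_k$ be the joint law of the noise, of replicas $X^1,X^2,\ldots$ of length $t_k$, and of an independent time $o$ that is uniform on $\{r_k-1\,,\ldots,r_k-L_k\}$. For $j\in\Z$ and distinct $a,b\ge1$, define
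\[
	D_j^{ab}:=|X^a_{o+j}-X^b_{o+j}|,\qquad
	O_j^{ab}:=\int_{o+j}^{o+j+1}f(X^a_r-X^b_r)\,\d r,\qquad
	h_j^a:=H_{o+j,o+j+1}(X^a).
\]
These variables are set to zero if $[o+j\,,o+j+1]\not\subset[0\,,t_k]$. For fixed $j$ that event has vanishing probability.

We view $D_j^{ab}$ as an element of the compact space $[0\,,\infty]$. By \eqref{energy}, the array $(D\,,O\,,h)$ converges in law along a subsequence. Fix such a subsequence, and let $\PP$ be the limit law, with expectation $\EE$. It is stationary in $j$ and exchangeable in the replica indices. By the ergodic theorem, the limits
\begin{equation}\label{Birkhoff}
	R_{ab}:=\lim_{\ell\to\infty}\frac1\ell\sum_{j=1}^\ell O_j^{ab}=\lim_{\ell\to\infty}\frac1\ell\sum_{j=1}^\ell O_{-j}^{ab},\qquad
	\bar h:=\lim_{\ell\to\infty}\frac1\ell\sum_{j=1}^\ell h^1_j
\end{equation}
exist $\PP$-a.s.\ and in $L^1(\PP)$. We denote the three averages in \eqref{Birkhoff} by $R^{\ell,+}_{ab}$, $R^{\ell,-}_{ab}$, and $h^\ell$. The main result of this section is the following.

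\begin{proposition}\label{pr:one}
	$\PP$-almost surely, $D_0^{12}<\infty$ and $R_{12}=1-\bar h/\beta>0$.
\end{proposition}

We prove it after three lemmas.

\begin{lemma}\label{lem:near}
	$\PP$-almost surely, $D_0^{ab}\le\sqrt d$ implies $R_{ab}>0$, and $R_{ab}>0$ implies $D_0^{ab}<\infty$. Furthermore, the $D_j^{ab}$, $j\in\Z$, are all finite or all infinite.
\end{lemma}

\begin{proof}
	We omit the indices $a,b$. Lemma \ref{lem:incr}, Markov's inequality, and \eqref{flat} give the following bounds, for large $K$ and $\varepsilon\in(0\,,1)$:
	\begin{gather*}
		\PP\{D_i<K,\ D_j>2K\}\le C|i-j|K^{-2},\qquad
		\PP\{D_j>K,\ O_j>\varepsilon\}\le C\varepsilon^{-1}K^{-2},\\
		\PP\{D_0<\tfrac32\sqrt d,\ O_0<\varepsilon/4\}\le C\varepsilon.
	\end{gather*}
	Indeed, they hold under $\PP_k$ up to $o(1)$, and they concern open events. For the last bound, note that on the event in question $X^a-X^b$ is farther than $\sqrt d$ from its value at time $o$ during at least half of $[o\,,o+\varepsilon]$.

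	The first bound proves the last assertion. The second shows that $O_j=0$ when $D_j=\infty$, which gives the second implication. The third shows that $O_0>0$ when $D_0\le\sqrt d$. Finally, $\{R=0\}$ is shift invariant, so $\EE[O_0\,;R=0]=\EE[R\,;R=0]=0$.
\end{proof}

The next lemma says that nearby replicas have the same overlap with any third one. We prove it by exchanging their futures.

\begin{lemma}\label{lem:swap}
	For distinct $a,b,c$, we have $R_{ac}=R_{bc}$ $\PP$-a.s.\ on $\{D_0^{ab}<\infty\}$.
\end{lemma}

\begin{proof}
	Work under $\PP_k$ with $o$ fixed. Let $\mathcal G$ be generated by the noise outside the time interval $(o\,,o+1)$. Let $\Pi$ be the $\mathcal G$-measurable probability measure proportional to $\cE_{0,o}\,\cE_{o+1,t_k}\,\d\mathbf P$, and write $\cE:=\cE_{o,o+1}$. Given $\mathcal G$, the law of $(X^a,X^b,X^c)$ has density
	\[
		w=\E\left[\left.\frac{\cE(X^a)\cE(X^b)\cE(X^c)}{(\int\cE\,\d\Pi)^3}\ \right|\ \mathcal G\right]
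	\]
	with respect to $\Pi^{\otimes3}$. Each $\cE(X)$ is lognormal, with a law that does not depend on $X$. H\"older's inequality and $(\int\cE\,\d\Pi)^{-12}\le\int\cE^{-12}\,\d\Pi$ give $w\le C$. Jensen's inequality gives $w\ge\e^{-3\beta^2/2}$.

	Under $\Pi$, the pieces of a path on $[0\,,o]$ and on $[o+1\,,t_k]$ have a joint law that is a product measure multiplied by $\bm p_1(X_{o+1}-X_o)$. Let $\mathcal S$ exchange the pieces of $X^a$ and $X^b$ on $[o+1\,,t_k]$. With $Y:=X^a-X^b$, this multiplies the density of the pieces by $\exp(-Y_o\cdot Y_{o+1})$. The event $\mathcal C_K:=\{D_0^{ab}<K,\ D_1^{ab}<K\}$ is invariant under $\mathcal S$, and on it the factor lies in $[\e^{-K^2},\e^{K^2}]$. Consequently,
	\[
		\PP_k(\mathcal C_K\cap\mathcal S^{-1}\mathcal A)\le C\e^{K^2}\,\PP_k(\mathcal A)
	\]
	for every event $\mathcal A$ that depends only on the paths outside $(o\,,o+1)$.

	Take $\mathcal A:=\{|R^{\ell,-}_{ac}-R^{\ell,+}_{ac}|\ge\varepsilon\}$ and let $k\to\infty$. By the portmanteau theorem,
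	\[
		\PP\left(\mathcal C_K\cap\{|R^{\ell,-}_{ac}-R^{\ell,+}_{bc}|>\varepsilon\}\right)
		\le C\e^{K^2}\,\PP\{|R^{\ell,-}_{ac}-R^{\ell,+}_{ac}|\ge\varepsilon\}.
	\]
	The right side tends to zero as $\ell\to\infty$, by \eqref{Birkhoff}. Now let $\varepsilon\downarrow0$ and $K\uparrow\infty$, and use the last assertion of Lemma \ref{lem:near}.
\end{proof}

Write $a\approx b$ if $a=b$ or $R_{ab}>0$. By Lemmas \ref{lem:near} and \ref{lem:swap}, $\approx$ is an equivalence relation, and $R_{ab}$ takes a single value over the distinct pairs in each class. Let $K_n$ be the number of classes that meet $\{1\,,\ldots,n\}$.

\begin{lemma}\label{lem:few}
	For every $m>0$, $\PP\{K_n>n^m\}\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
	Consider the event that $\{1\,,\ldots,n\}$ can be split into at most $n^m$ groups with $D_0^{ab}\le\sqrt d$ inside each group. This event is closed, and under $\PP$ it implies $K_n\le n^m$, by Lemma \ref{lem:near}. Under $\PP_k$ it occurs whenever $X_o^1,\ldots,X_o^n$ visit at most $n^m$ cubes. So its complement has $\PP_k$-probability at most
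	\[
		\sup_{r\le t_k}\P\{\mathcal N_n(\rho_{t_k,r})\ge n^{m/2}\}+n^{-m/2}+o(1).
	\]
	Let $k\to\infty$ and apply Proposition \ref{pr:sparse}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:one}]
	Let $\Psi$ be a smooth, compactly supported function of $h^\ell$ and of $(R^{\ell,+}_{ab})_{a<b\le n}$. Fix $o$ and apply \eqref{IBP} with $L=\ell^{-1}H_{o+1,o+\ell+1}$. Here $\Var L=1/\ell$, and by \eqref{cov} we have $c^1=1$ and $c^l=R^{\ell,+}_{1l}$ for $l\ge2$. Average over $o$ and let $k\to\infty$, using \eqref{energy} for uniform integrability. We obtain
	\[
		\EE[h^\ell\Psi]=\frac1\ell\,\EE[\partial_h\Psi]+\beta\,\EE\Big[\Psi\cdot\Big(1+\sum_{l=2}^nR^{\ell,+}_{1l}-nR^{\ell,+}_{1,n+1}\Big)\Big].
	\]
	Let $\ell\to\infty$. With $\mathcal G_n:=\sigma(\bar h\,;R_{ab},\,a<b\le n)$, the result is
	\begin{equation}\label{GG}
		\EE[R_{1,n+1}\mid\mathcal G_n]=\frac1n\Big(1-\frac{\bar h}\beta+\sum_{l=2}^nR_{1l}\Big).
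	\end{equation}

	On the event $\{1\approx2\}$ define
	\[
		\alpha:=1-\frac{1-\bar h/\beta}{R_{12}}.
	\]
	On that event, $R_{1l}=R_{12}\1_{\{l\approx1\}}$ for every $l\ge2$. Let $j_n$ be the number of $l\le n$ with $l\approx1$. Dividing \eqref{GG} by $R_{12}$, we find that
	\[
		\PP(n+1\approx1\mid\mathcal G_n)=\frac{j_n-\alpha}{n}\qquad\text{on }\{1\approx2\},\text{ for all }n\ge2.
	\]
	This identity and Lemma \ref{lem:few} are the hypotheses of Lemma \ref{lem:urn} in the Appendix. That lemma shows that $1\approx2$ and $\alpha=0$ almost surely. Lemma \ref{lem:near} then gives $D_0^{12}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:path}]
	Suppose that \eqref{path} fails, and write $Y:=X^1-X^2$. Then there are $\delta>0$, integers $L_k\to\infty$, and times $r_k\le t_k$ such that
	\[
		\E\<\1_{\{|Y_{r_k}|>L_k\}}\>_{t_k}\ge\delta.
	\]
	Lemma \ref{lem:incr} gives $r_k\ge\delta L_k^2/(2d)$. So $L_k\le r_k$ for large $k$, and the construction of this section applies. By the same lemma,
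	\[
		\PP_k\{|Y_{r_k}-Y_o|>L_k/2\}\le8d/L_k\to0.
	\]
	Hence $\PP\{D_0^{12}=\infty\}\ge\delta$, contrary to Proposition \ref{pr:one}. This proves \eqref{path}.

	If $V$ is a real random variable with median $v$ and $V'$ is an independent copy, then $\P\{|V-v|>K\}\le2\P\{|V-V'|>K\}$. Applied to each coordinate under the polymer measure, this gives the assertion about $\gamma_t$.
\end{proof}

\section{Proofs of Theorems \ref{th:island} and \ref{th:RS}}\label{sec:rest}

\begin{proof}[Proof of Theorem \ref{th:island}]
	{\em The case $\lambda<0$.} For $t\ge1$, let $\mu:=\rho_{t-1,t-1}$ and $g:=\gamma_{t-1}(t-1)$. Put
	\[
		w(y):=\frac{u(t\,,y)}{Z_{t-1}}=\int G(t-1\,,x\,;t\,,y)\,\mu(\d x),\qquad
		T_K:=\sum_{z:|z-g|>K}\ \sup_{Q_z}w.
	\]
	By Lemma \ref{lem:one-step}, $w$ is continuous and $\sum_z\sup_{Q_z}w<\infty$ a.s. In particular, $w$ attains its maximum. The same lemma gives, for large $K$,
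	\[
		\E[T_K\mid\cF_{t-1}]\le C\mu\{x:|x-g|>K/3\}+C\e^{-cK^2}.
	\]
	Thus $\sup_{t\ge1}\E T_K\to0$ as $K\to\infty$, by Theorem \ref{th:path}. Jensen's inequality gives $\E[(\int w)^{-1}]\le\e^{\beta^2}$.

	Fix $\varepsilon>0$. The following choices can be made uniformly in $t$. Choose $a>0$ with $\P\{\int w<2a\}\le\varepsilon$, and then $K_0$ with $\P\{T_{K_0}>a\}\le\varepsilon$. Off these two events, the ball of radius $K_0+\sqrt d$ about $g$ carries $w$-mass at least $a$. So $\max w\ge b$ there, for a nonrandom $b>0$. Now choose $K_1$ with $\P\{T_{K_1}\ge\min(b\,,\varepsilon a)\}\le\varepsilon$. Off all three events, $|x_t-g|\le K_1+\sqrt d$, and the integral of $w$ over $\{|x-x_t|>2(K_1+\sqrt d)\}$ is at most $\varepsilon\int w$. The expectation in \eqref{island} is therefore at most $4\varepsilon$ for $K\ge2(K_1+\sqrt d)$.

	{\em The case $\lambda=0$.} By \eqref{flat}, \eqref{Ito}, and Lemma \ref{lem:F'},
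	\[
		\theta\,\E\max_z\rho_{t,t}(Q_z)^2\le\E\<f(X^1_t-X^2_t)\>_t\to0.
	\]
	Every ball of radius $K$ is covered by a bounded number of cubes, so the second assertion follows.

	{\em Conditions for $\lambda<0$.} Suppose that $\lambda=0$. Then $W_n$ is a nonnegative martingale, so $m_*\ge1$ by the maximal inequality. Proposition \ref{pr:dichotomy} improves this to $m_*\ge1+2/d$. By \eqref{poly}, $\E W_n^q$ grows at most polynomially for every $q\in[1\,,1+2/d)$. We show that this is impossible in the two stated situations.

	Let $d\le2$. Interpolate between $q<2$ and the bound $\E W_n^3\le\e^{3\beta^2n}$, and let $q\uparrow2$. This gives $\E W_n^2=\e^{o(n)}$. On the other hand, \eqref{cov} yields
	\[
		\E W_n^2=\int_{Q_0\times Q_0}\big(\e^{n(\Delta+\beta^2f)}1\big)(x-x')\,\d x\,\d x'.
	\]
	In dimensions one and two, $\Delta+\beta^2f$ has a positive top eigenvalue for every $\beta>0$ \cite{Simon}. The corresponding eigenfunction is positive and bounded. Hence $\E W_n^2$ grows exponentially, a contradiction.

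	For general $d$, take $q=1+1/d$, so that $q\theta>1$. Brownian motion started uniformly in $Q_0$ stays in the ball of radius $2\sqrt d$ up to time $n$ with probability at least $\e^{-C_dn}$, where $C_d$ depends only on $d$. Let $\overline H$ be the average of $H_{0,n}$ over these paths. It is a centered Gaussian variable, with variance at least $\theta n$ by \eqref{flat}. Jensen's inequality gives $W_n\ge\exp(-C_dn+\beta\overline H-\beta^2n/2)$. Therefore
	\[
		\E W_n^q\ge\exp\left(qn\left[\tfrac12\beta^2(q\theta-1)-C_d\right]\right),
	\]
	which grows exponentially when $\beta$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:RS}]
	Write $\mathcal R_t:=t^{-1}\int_0^tf(X^1_r-X^2_r)\,\d r$ and $\mathcal H_t:=t^{-1}H_{0,t}(X^1)$. Given $t_k\to\infty$, use the construction of \S\ref{sec:path} with $r_k=t_k$ and $L_k=\lfloor t_k\rfloor$. Along the subsequence chosen there, Proposition \ref{pr:one} and \eqref{energy} imply that
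	\[
		\lim_{\ell\to\infty}\lim_{k\to\infty}\EE_k\left|R^{\ell,+}_{12}-1+h^\ell/\beta\right|=0.
	\]
	The averages of $R^{\ell,+}_{12}$ and $h^\ell$ over $o$ differ from $\mathcal R_{t_k}$ and $\mathcal H_{t_k}$ by $O(\ell/t_k)$ in $L^1$, again by \eqref{energy}. Since $\{t_k\}$ was arbitrary,
	\begin{equation}\label{R=H}
		\lim_{t\to\infty}\E\<|\mathcal R_t-1+\mathcal H_t/\beta|\>_t=0.
	\end{equation}

	Next, let $\Phi_t(b):=t^{-1}\log\mathbf E\,\e^{bH_{0,t}}$. By \eqref{conc}, $\Phi_t(b)\to\Phi(b):=\lambda(b)+b^2/2$ in probability for each $b>0$. For $\varepsilon,a>0$,
	\[
		\<\1_{\{\mathcal H_t>\Phi'(\beta)+\varepsilon\}}\>_t\le\exp\left(t\left[\Phi_t(\beta+a)-\Phi_t(\beta)-a(\Phi'(\beta)+\varepsilon)\right]\right).
	\]
	If $a$ is small, the right side tends to zero in probability. The lower deviations are handled in the same way. By \eqref{energy}, $\E\<\mathcal H_t^2\>_t$ is bounded for $t\ge1$. Hence $\E\<|\mathcal H_t-\lambda'(\beta)-\beta|\>_t\to0$. Together with \eqref{R=H}, this proves the theorem.
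\end{proof}

\appendix
\section{Appendix}

The first lemma supplies the one-step bounds that were used in \S\ref{sec:tail} and \S\ref{sec:rest}.

\begin{lemma}\label{lem:one-step}
	For each $s\ge0$, the kernel $G(s\,,\cdot\,;s+1\,,\cdot)$ is a.s.\ continuous. There are random variables $\Xi_s(z\,,z')$ and $\Theta_s(z)$ with the properties listed in and after \eqref{one-step}.
\end{lemma}

\begin{proof}
	We may take $s=0$. For a continuous path $b$ with $b_0=b_1=0$, let $b^{x,y}_r:=b_r+(1-r)x+ry$. By \eqref{cov}, the Gaussian field $(x\,,y)\mapsto H_{0,1}(b^{x,y})$ has covariance
	\[
		\int_0^1f\big((1-r)(x-x')+r(y-y')\big)\,\d r.
	\]
	This is smooth and stationary, and it does not depend on $b$. So the field is continuous, and the supremum of its absolute value over $Q_z\times Q_{z'}$ has exponential moments of all orders, uniformly in $b,z,z'$. Now let $b$ be a standard Brownian bridge, with expectation $\mathbf E_b$, and define
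	\begin{align*}
		\Xi_0(z\,,z')&:=\sup_{Q_z\times Q_{z'}}\bm p_1(y-x)\cdot\mathbf E_b\Big[\sup_{Q_z\times Q_{z'}}\cE_{0,1}(b^{x,y})\Big],\\
		\Theta_0(z)&:=\inf_{Q_z\times Q_z}\bm p_1(y-x)\cdot\mathbf E_b\Big[\1_{\{\max|b|\le1\}}\inf_{Q_z\times Q_z}\cE_{0,1}(b^{x,y})\Big].
	\end{align*}
	Then \eqref{one-step} holds, and $\E\,\Xi_0(z\,,z')\le C\e^{-c|z-z'|^2}$. The variable $\Theta_0(z)$ is a.s.\ positive, its law does not depend on $z$, and it involves only the noise near $z$. Continuity of $G$ follows by dominated convergence.
\end{proof}

The second lemma concerns exchangeable partitions. When $\alpha\in(0\,,1)$ is constant, rule \eqref{urn} is that of the Poisson--Dirichlet partition, which has order $n^\alpha$ classes among the first $n$ indices. Here $\alpha$ is random, and the rule is assumed for one class only.

\begin{lemma}\label{lem:urn}
	Let $\approx$ be an exchangeable random equivalence relation on $\{1,2,\ldots\}$, and let $\alpha$ be a random variable defined on $E:=\{1\approx2\}$. Assume that their joint law is invariant under finite permutations that fix $1$ and $2$. Let $j_n$ be the number of $l\le n$ with $l\approx1$, and let $K_n$ be the number of classes that meet $\{1\,,\ldots,n\}$. Suppose that, on $E$ and for all $n\ge2$,
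	\begin{equation}\label{urn}
		\PP\left(n+1\approx1\ \middle|\ \alpha\text{ and the restriction of $\approx$ to }\{1\,,\ldots,n\}\right)=\frac{j_n-\alpha}{n}.
	\end{equation}
	Suppose also that $\PP\{K_n>n^m\}\to0$ for every $m>0$. Then almost surely there is only one class, and $\alpha=0$.
\end{lemma}

\begin{proof}
	The case $n=2$ of \eqref{urn} shows that $0\le\alpha\le2$ on $E$. Call $l$ an {\em outsider} if $l\not\approx1$. Given $E$ and $\alpha$, the sequence that records which of $3,4,\ldots$ are outsiders is a P\'olya urn with initial weights $\alpha$ and $2-\alpha$. Thus the outsiders have a positive limiting frequency on $\{\alpha>0\}$.

	Suppose that $E_a:=E\cap\{\alpha\ge a\}$ has positive probability for some $a>0$, and fix $m\in(0\,,a)$. Let $A_k$ be the event that the first $k$ outsiders lie in at most $k^m$ classes. On $E_a$, with probability tending to one, the $k$th outsider is at most $k^2$ and $K_{k^2}\le k^m$. Hence
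	\begin{equation}\label{Ak}
		\PP(E_a\cap A_k)\to\PP(E_a)>0.
	\end{equation}

	Fix $k$, and condition on $E$ and on a value $\alpha>0$. For $j\ge2$, prescribe which $k$ of the indices $3,\ldots,j+k$ are the outsiders. Let $\pi_j$ be the probability of this pattern, and $\pi_j'$ the probability of the pattern together with $A_k$. By exchangeability, neither depends on which $k$ indices were prescribed. Appending one more index to the class of $1$ and using \eqref{urn}, we get
	\[
		\pi_{j+1}=\frac{j-\alpha}{j+k}\,\pi_j,\qquad\pi'_{j+1}=\frac{j-\alpha}{j+k}\,\pi'_j.
	\]
	So $\pi_j'=(\pi_2'/\pi_2)\pi_j$ for all $j$. The patterns that end with their $k$th outsider partition the sample space. Summing over them gives $\pi_2'=\pi_2\,\PP(A_k\mid E,\alpha)$. Moreover, on $E_a$,
	\[
		\pi_2=\prod_{n=2}^{k+1}\Big(1-\frac{2-\alpha}{n}\Big)\ge c\,k^{a-2}.
	\]

	Let $p_k$ be the probability that $\{1\,,2\}$ is a class of the restriction of $\approx$ to $\{1\,,\ldots,k+2\}$ and that $K_{k+2}\le k^m+1$. By \eqref{Ak} and the preceding bounds, $p_k\ge ck^{a-2}$ for large $k$. By exchangeability, $\binom{k+2}2p_k$ is the expected number of two-element classes of that restriction on the event $\{K_{k+2}\le k^m+1\}$. It is therefore at most $k^m+1$. This contradicts $m<a$.

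	We conclude that $\alpha=0$ on $E$. Then \eqref{urn} gives $\PP\{1\approx2,\ 1\not\approx3\}=0$. By exchangeability, almost surely either all indices are equivalent or no two are. In the second case $K_n=n$ for all $n$, so that case has probability zero.
\end{proof}

\end{document}
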